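\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Ulam's floating body problem without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ulam asked whether a solid of uniform density that floats in every position must be a ball. For density $1/2$ in $\R^n$, $n\ge3$, the known convex counterexamples are bodies of revolution. In 2009, Wegner found formal series suggesting that there are many more, and that their water planes can be prescribed at will. We prove that this is so. Given a smooth family of hyperplanes, one orthogonal to each line through the origin, and a sufficiently large volume, exactly one convex body of that volume floats in every position with these hyperplanes as its water planes. It follows that every finite subgroup of $O(n)$ not containing $-I$, the trivial group included, is the symmetry group of such a body.
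\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a convex body in $\R^n$. For each $u\in S^{n-1}$ there is a unique number $t_K(u)$ such that the hyperplane
$$\{x\in\R^n:\ip xu=t_K(u)\}$$
bisects the volume of $K$. The function $t_K$ is odd. We call these hyperplanes the \emph{water planes} of $K$, because they are the possible positions of the surface of a liquid in which $K$ floats with relative density $1/2$. We say that $K$ \emph{floats in every position} if, for each $u$, the line joining the centroids of the two halves is parallel to $u$.

In Problem~19 of the Scottish Book, Ulam asked whether only a ball can float in every position, at any given density; see \cite[Problem~A6]{CFG} and the survey \cite{ARSY2}. The planar case with density $1/2$ has been understood since the work of Auerbach \cite{Au} in 1938. One chooses the envelope of the water lines and moves a long segment so that it touches the envelope at its midpoint. The endpoints then trace the boundary of a solution. Thus the planar solutions are described by an arbitrary odd function and a size. Planar solutions for other densities were found by Wegner \cite{We1}.

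Much less is known for $n\ge3$. Schneider \cite{Sc} and Falconer \cite{Fa} showed that a centrally symmetric solution of density $1/2$ is a ball; see also \cite{FSWZ}. V\'arkonyi \cite{Va} constructed nonspherical solids of revolution in $\R^3$ that float in every position, and Ryabogin \cite{Ry} obtained strictly convex ones for all $n\ge3$, building on work of Nazarov, Ryabogin, and Zvavitch \cite{NRZ}. In these constructions, rotational symmetry reduces the problem to integral equations in one variable. As far as we know, no convex solution other than a body of revolution has been found.

In 2009, however, Wegner \cite{We2} showed that in any dimension one may prescribe the water planes and solve for the radial function as a formal power series starting at the ball. As is pointed out in \cite{Va}, this leaves open whether the corresponding bodies exist. Our purpose is to settle this question. We show that for every smooth odd function $t$ and every sufficiently large volume there is a convex body $K$ of that volume with $t_K=t$ which floats in every position, and that it is unique among all convex bodies, smooth or not. Auerbach's description therefore has a counterpart in every dimension, and it accounts for all smooth solutions near the ball. We also determine which finite groups are symmetry groups of solutions.

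The starting point is the idea with which Gardner, Ryabogin, Yaskin, and Zvavitch \cite{GRYZ} answered Klee's question on inner section functions. An odd perturbation of the ball displaces a distinguished hyperplane in each direction. The quantity measured on that hyperplane is nevertheless an even function close to a constant, so it can be matched by an even perturbation, found by inverting the spherical Radon transform. In \cite{GRYZ} one inversion suffices, because the body sought is origin symmetric. Ours is not, so the inversion has to be repeated infinitely often, for transforms whose hyperplanes miss the origin.

We control this process with the Nash--Moser theorem. Here we follow Guillemin's construction of Zoll surfaces \cite{Gu} and its extension to minimal hypersurfaces by Ambrozio, Marques, and Neves \cite{AMN}. From \cite{AMN} we take the device of finding a tame right inverse by composing a generalized Radon transform with a dual one. That such compositions are pseudodifferential operators goes back to Guillemin and Sternberg \cite{GS}. The further steps needed here are a lower bound for a coupled pair of transforms, one odd and one even (Lemma~\ref{lower}), and a uniqueness argument for nonsmooth bodies (Lemma~\ref{unique}).

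Section~\ref{prelim} collects notation and the results we quote. The theorems are stated and proved in Section~\ref{main}, and Section~\ref{conclude} gives some further consequences.

\section{Definitions, notation, and preliminaries}\label{prelim}

Throughout, $n\ge3$, $S=S^{n-1}$, and $\alpha=(n-2)/2$. We write $o$ for the origin, $B^n$ for the unit ball, $V$ for volume of the appropriate dimension, and $\rho_K$ for the radial function of $K$. The parallel section function is $A_{K,u}(s)=V(K\cap(u^\perp+su))$. The odd functions in $C^\infty(S)$ form the space $C_o^\infty(S)$. Neighborhoods in spaces of smooth functions refer to the $C^\infty$ topology. Constants denoted by $C$ may change from line to line.

Let $\Delta$ be the Laplacian on $S$ and $\Lambda=(1-\Delta)^{1/2}$. The Sobolev space $H^s$ has norm $\|f\|_s=\|\Lambda^sf\|_{L^2(S)}$, while $|f|_m$ is the $C^m$ norm. The letter $\Omega$ ranges over the vector fields $u_a\partial_b-u_b\partial_a$, $a<b$, which generate the rotations of $S$. They satisfy $\sum_\Omega\Omega f\,\Omega g=\ip{\nabla f}{\nabla g}$.

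For each integer $l$, define a distribution $k_l$ on $\R$ by
$$k_l(s)=\frac{s^{l-1}\sgn s}{2(l-1)!}\quad(l\ge1),\qquad k_l=\delta^{(-l)}\quad(l\le0).$$
Then $k_l$ has the parity of $l$, is homogeneous of degree $l-1$, and satisfies
\begin{equation}\label{kl}
k_l'=k_{l-1},\qquad s\,k_{l-1}(s)=(l-1)k_l(s).
\end{equation}
Put
$$(R_lf)(u)=\int_Sk_l(\ip vu)f(v)\,dv.$$
Thus $R_0$ is the spherical Radon transform, and $R_1$ and $R_2$ are essentially the hemispherical and cosine transforms. Clearly $R_l$ annihilates functions whose parity differs from that of $l$. Let $P_m$ be the Legendre polynomial of degree $m$ and dimension $n$. By the Funk--Hecke theorem (see \cite[Section~3.4]{Gr}), the eigenvalues of $R_{-1},R_0,R_1,R_2$ on spherical harmonics of degree $m$ and of the right parity are, up to a common positive factor,
$$-mP_{m-1}(0),\qquad P_m(0),\qquad \frac{P_{m-1}(0)}{m+n-2},\qquad \frac{P_m(0)}{(1-m)(m+n-1)}.$$
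For even $m$, $|P_m(0)|$ is comparable to $(1+m)^{-\alpha}$. Hence, for $-1\le l\le2$ and on functions having the parity of $l$,
\begin{equation}\label{iso}
R_l:H^s\to H^{s+\alpha+l}\quad\text{is an isomorphism.}
\end{equation}

We use the language of Hamilton \cite{Ha}. A continuous map $\Phi$, defined on an open set in a space of smooth functions on a compact manifold and taking values in another such space, is \emph{tame} if each point has a neighborhood on which $|\Phi(f)|_m\le C_m(1+|f|_{m+r})$ for some $r$ and all $m$. It is \emph{smooth tame} if it is smooth and it and all its derivatives are tame. Compositions of smooth tame maps are smooth tame. Nonlinear differential operators, composition of smooth maps, and inversion of diffeomorphisms are smooth tame; see \cite[Part~II, Section~2]{Ha}. The \emph{Nash--Moser theorem} \cite[Theorems~II.3.1.1 and~III.1.1.1]{Ha} states the following. Suppose that $\Phi$ is smooth tame, that $D\Phi(f)$ is invertible for all $f$ in an open set, and that $(f,g)\mapsto D\Phi(f)^{-1}g$ is tame. Then $\Phi$ is locally invertible on that set, and its local inverses are smooth tame.

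\section{Main result}\label{main}

\begin{thm}\label{mainthm}
Let $n\ge3$ and $t\in C^\infty_o(S)$. There is a $V_0$ such that for each $V_1>V_0$, exactly one convex body $K$ in $\R^n$ floats in every position and satisfies $V(K)=V_1$ and $t_K=t$. The boundary of $K$ is $C^\infty$ with positive curvature. An isometry maps $K$ onto itself if and only if it permutes the hyperplanes $u^\perp+t(u)u$, $u\in S$.
\end{thm}

\begin{cor}\label{groups}
Let $n\ge3$. A finite subgroup $\Gamma$ of $O(n)$ is the full symmetry group of a convex body that floats in every position if and only if $-I\notin\Gamma$.
\end{cor}

For a body $K$ and an odd function $t$, let
$$F_l(K,t)(u)=\int_Kk_l\bigl(\ip xu-t(u)\bigr)\,dx.$$
In particular, $F_0(K,t)(u)=A_{K,u}(t(u))$ and $F_{-1}(K,t)(u)=-A_{K,u}'(t(u))$. These two are used only for smooth $K$ near $B^n$ and small $t$. The function $F_l(K,t)$ has the parity of $l$. We also write $F_l(\rho,t)$ when $\rho=\rho_K$.

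From now on, $i\in\{-1,1\}$ and $j\in\{0,2\}$ are fixed. Theorem~\ref{mainthm} needs only the case $(i,j)=(1,2)$ of the next result.

\begin{thm}\label{local}
The map
$$\Phi(\rho,t)=\bigl(F_i(\rho,t)+F_j(\rho,t),\,t\bigr)$$
is a bijection, with smooth inverse, from a neighborhood of $(1,0)$ in $C^\infty(S)\times C^\infty_o(S)$ onto a neighborhood of $(F_j(B^n,0),0)$ in the same space.
\end{thm}

We prepare for the proofs with seven lemmas. The first is classical (compare \cite{FSWZ} and \cite{Ry}).

\begin{lem}\label{float}
A convex body $K$ satisfies $t_K=t$ and floats in every position if and only if $F_1(K,t)=0$ and $F_2(K,t)$ is constant.
\end{lem}

\begin{proof}
The equation $F_1(K,t)=0$ says that $t=t_K$. Assume that it holds. Let $Z$ be the compact convex set of all points $\int_Kxf(x)\,dx$, where $|f|\le1$ and $\int_Kf=0$. For such $f$ and $u\in S$,
$$\int_K\ip xu f(x)\,dx=\int_K\bigl(\ip xu-t(u)\bigr)f(x)\,dx\le2F_2(K,t)(u),$$
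with equality precisely when $f(x)=\sgn(\ip xu-t(u))$ almost everywhere. So the support function $h$ of $Z$ equals $2F_2(K,t)$ on $S$, and each support set of $Z$ is a point. Therefore $h$ is differentiable, and $\nabla h(u)$ is $V(K)/2$ times the difference of the centroids of the two halves of $K$. This is parallel to $u$ for all $u$ if and only if $h$ is constant on $S$.
\end{proof}

Let $\psi_0(v,u)=\ip vu$. By a \emph{phase} we mean a function $\psi\in C^\infty(S\times S)$ that is odd in $u$ and close to $\psi_0$. We do not assume that it is odd in $v$. For a phase $\psi$ and $a\in C^\infty(S\times S)$, define
$$(T_l[\psi,a]\varphi)(u)=\int_Sk_l(\psi(v,u))\,a(v,u)\varphi(v)\,dv.$$
The adjoint $T_l[\psi,a]^*$ is obtained by integrating the same kernel with respect to $u$.

\begin{lem}\label{tame}
$\mathrm{(i)}$ Let $Y$ be a compact manifold, possibly with boundary. Let $q_1^0,q_2^0\in C^\infty(Y\times S)$, and suppose that at each point, those of the two functions that vanish have linearly independent gradients in the variable $v\in S$. Then, for $q_1,q_2$ near $q_1^0,q_2^0$ and $a\in C^\infty(Y\times S)$, the integrals
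$$\int_Sk_l(q_1)\,a\,dv\qquad\text{and}\qquad\int_Sk_l(q_1)\delta(q_2)\,a\,dv$$
are smooth tame functions of $(q_1,q_2,a)$ with values in $C^\infty(Y)$. For the first integral, $q_2^0$ may be omitted.

$\mathrm{(ii)}$ The maps $(\psi,a,\varphi)\mapsto T_l[\psi,a]\varphi$ and $(\psi,a,g)\mapsto T_l[\psi,a]^*g$ are smooth tame. So is $F_l$ near $(1,0)$, and
\begin{equation}\label{lin}
D_\rho F_l(\rho,t)=T_l[\psi_{\rho,t},\rho(v)^{n+l-2}],\qquad \psi_{\rho,t}(v,u)=\ip vu-\frac{t(u)}{\rho(v)}.
\end{equation}
\end{lem}

\begin{proof}
(i) Using a fixed partition of unity, we may assume that $a$ is supported near one point. If $q_\nu^0$ does not vanish there, the corresponding factor is a smooth function of $q_\nu$. The $q_\nu^0$ that do vanish can be completed to local coordinates in $v$. Replacing them by the $q_\nu$, and cutting off the difference outside a neighborhood of the support of $a$, defines a diffeomorphism close to the identity that fixes the $Y$ variable. It and its inverse are smooth tame functions of $(q_1,q_2)$. After this change of variables, we are applying a fixed distribution in $v$ to a smooth tame function of $(q_1,q_2,a)$, and that is a tame linear operation.

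(ii) The first assertion follows from (i). Let $\rho_\sigma=1+\sigma(\rho-1)$. Polar coordinates and the homogeneity of $k_l$ give
$$F_l(\rho,t)=F_l(B^n,t)+\int_0^1T_l[\psi_{\rho_\sigma,t},\rho_\sigma^{n+l-2}](\rho-1)\,d\sigma$$
for $l\ge1$. For $l\le0$, the same formula follows by differentiating with respect to the number $t(u)$. Now $F_l(B^n,t)(u)$ is a smooth function of $t(u)\in(-1,1)$, so $F_l$ is smooth tame. The same computation along a segment starting at $\rho$ yields (\ref{lin}).
\end{proof}

Let $M$ be the compact manifold of triples $(u',w,r)$, where $u',w\in S$ are orthogonal and $0\le r\le\pi$. If $u\ne\pm u'$, the equation $u=u'\cos r+w\sin r$ determines $w$ and $r$. For $l\ge0$ and $c\in C^\infty(M)$, put
$$(G_l[c]g)(u)=\int_S(\sin r)^{l-1}c(u',w,r)\,g(u')\,du'.$$

\begin{lem}\label{polar}
Let $l\ge0$.

$\mathrm{(i)}$ For each $s$ there are $C$ and $N$ such that $G_l[c]:H^s\to H^{s+2\alpha+l}$ has norm at most $C|c|_N$.

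$\mathrm{(ii)}$ We have $T_l[\psi,a]\,T_0[\psi,b]^*=G_l[c]$, where $c$ is a smooth tame function of $(\psi,a,b)$.

$\mathrm{(iii)}$ If $\chi,\chi_1\in C^\infty(S)$ are supported in the same cap of radius $\pi/8$, then $\chi_1T_0[\psi,1]^*\,T_0[\psi,1]\chi=G_0[c]$, where $c\in C^\infty(M)$ depends continuously on $\psi$.
\end{lem}

\begin{proof}
(i) The kernel is smooth away from $r=0$ and $r=\pi$, and the antipodal map interchanges these two sets. So we may assume that $c$ is supported near $r=0$. In local coordinates the kernel is then a compactly supported function $E(u',z)$, $z=u-u'$, with
$$|\partial_{u'}^\beta\partial_z^\gamma E|\le C_{\beta,\gamma}\,|c|_{|\beta|+|\gamma|}\,|z|^{l-1-|\gamma|}.$$
It is integrable in $z\in\R^{n-1}$, since $l-1>-(n-1)$. Take its Fourier transform in $z$, split the integral smoothly at $|z|=1/|\xi|$, and integrate by parts in the outer piece. This shows that the transform is a symbol of order $-(n-1)-(l-1)=-2\alpha-l$, each of whose seminorms is bounded by a multiple of some $|c|_N$. The Sobolev continuity of pseudodifferential operators \cite[Section~18.1]{Ho} gives (i).

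(ii) Define
$$q(u',w,r,v)=\frac{\psi(v,u'\cos r+w\sin r)-\psi(v,u')\cos r}{\sin r}.$$
The numerator vanishes at $r=0$ and, because $\psi$ is odd in its second variable, also at $r=\pi$. Hence $q\in C^\infty(M\times S)$, and $\psi\mapsto q$ is linear and tame. When $\psi=\psi_0$ we have $q=\ip vw$. Therefore Lemma~\ref{tame}(i) applies to
$$c(u',w,r)=\int_Sk_l(q)\,\delta(\psi(v,u'))\,a(v,u)b(v,u')\,dv.$$
Where $\psi(v,u')=0$ we have $\psi(v,u)=q\sin r$. By homogeneity, the kernel of the composition is thus $(\sin r)^{l-1}c$ for $u'\ne\pm u$.

There is no further contribution from $u'=\pm u$. For $l\ge1$ this follows from Fubini's theorem. For $l=0$ and fixed $u$, the composition integrates $g(u')$ against a smooth density on the manifold $\{(v,u'):\psi(v,u)=\psi(v,u')=0\}$. This manifold has dimension $2(n-2)$, while its subset where $u'=\pm u$ has the smaller dimension $n-2$.

(iii) Repeat the proof of (ii) with $u$ and $v$ interchanged. Only $r\le\pi/4$ occurs, so oddness is not needed.
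\end{proof}

If $l\le-1$, then $k_l(\psi)$ is supported where $\psi=0$. Near that set,
$$k_l(\psi)=|\nabla\psi|^{-2}\sum_\Omega(\Omega\psi)\,\Omega\bigl(k_{l+1}(\psi)\bigr),$$
where the derivatives may be taken either all in $u$ or all in $v$. Consequently, for $l\le-1$,
\begin{equation}\label{down}
\begin{split}
T_l[\psi,a]&=\sum_\Omega\Omega\,T_{l+1}[\psi,b_\Omega]+T_{l+1}[\psi,b]\\
&=\sum_\Omega T_{l+1}[\psi,b'_\Omega]\,\Omega+T_{l+1}[\psi,b'],
\end{split}
\end{equation}
where the new amplitudes are smooth tame functions of $(\psi,a)$.

\begin{lem}\label{bounded}
For each integer $l$ and real $s$, there are $C$, $N$, and a neighborhood of $\psi_0$ such that
$$\|T_l[\psi,a]\varphi\|_{s+\alpha+l}\le C|a|_N\|\varphi\|_s$$
for all phases $\psi$ in that neighborhood.
\end{lem}

\begin{proof}
Expand $a=\sum_\nu a_\nu(v)Y_\nu(u)$ in spherical harmonics in $u$, so that $T_l[\psi,a]=\sum_\nu Y_\nu T_l[\psi,1]a_\nu$. For each $m$ there is an $N$ with $\sum_\nu|a_\nu|_m|Y_\nu|_m\le C|a|_N$. Hence, for given $l$ and $s$, it is enough to treat $a=1$.

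Let $T=T_0[\psi,1]$. By Lemma~\ref{polar}, $TT^*:H^{-\alpha}\to H^\alpha$ is bounded, uniformly for $\psi$ near $\psi_0$. So the same is true of $T^*:H^{-\alpha}\to L^2$ and of $T:L^2\to H^\alpha$. This is the case $l=s=0$.

Both $\Omega T$ and $T\Omega$ have the form $T_{-1}[\psi,a]$. The second expression in (\ref{down}), applied to $\Omega T$, allows us to pass from $s$ to $s+1$. The first, applied to $T\Omega$, allows us to pass from $s$ to $s-1$, since each $\varphi\in H^{s-1}$ is a sum $\varphi_0+\sum\Omega\varphi_\Omega$ with $\varphi_0$ and $\varphi_\Omega$ bounded in $H^s$ by $C\|\varphi\|_{s-1}$. Interpolation completes the case $l=0$.

For $l<0$, use (\ref{down}) and induction. For $l>0$, use induction together with
$$\Omega\,T_l[\psi,1]=T_{l-1}[\psi,\Omega\psi],\qquad \|f\|_s\le C\sum_\Omega\|\Omega f\|_{s-1}+C\Bigl|\int_Sf\Bigr|.$$
The last term causes no difficulty, because $T_l[\psi,1]^*1$ is smooth and depends continuously on $\psi$.
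\end{proof}

For $p=(\rho,t)$ near $p_0=(1,0)$, let
$$L_p=\Lambda^{\alpha+i}D_\rho F_i(p)+\Lambda^{\alpha+j}D_\rho F_j(p).$$
The first summand takes values in odd functions and the second in even functions. By Lemma~\ref{bounded}, $L_p$ is bounded on $L^2$, and by (\ref{iso}), $L_{p_0}$ is invertible. Since the singularities of the kernel move with $p$, we cannot treat $L_p$ as a small perturbation of $L_{p_0}$ in operator norm. The next two lemmas get around this.

\begin{lem}\label{lower}
There is a $C$ such that $\|\varphi\|_0\le C\|L_p\varphi\|_0$ for all $\varphi\in L^2$ and all $p$ near $p_0$.
\end{lem}

\begin{proof}
If not, there are $p_m\to p_0$ in $C^\infty$ and $\varphi_m$ with $\|\varphi_m\|_0=1$ and $L_{p_m}\varphi_m\to0$. For smooth $g$, we have $L_{p_m}^*g\to L_{p_0}^*g$ by Lemma~\ref{tame}, and the functions $L_{p_0}^*g$ are dense in $L^2$. So $\varphi_m\to0$ weakly in $L^2$, and hence strongly in $H^{-1}$.

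Let $\psi_m$ be the phase belonging to $p_m$. For an integer $l$ and $\chi\in C^\infty(S)$, consider the sequence
$$E_l(\chi)=T_l[\psi_m,1](\chi\varphi_m),\qquad m=1,2,\dots.$$
By Lemma~\ref{bounded}, it is bounded in $H^{\alpha+l}$ and tends to zero in $H^{\alpha+l-1}$. Call the pair $(l,\chi)$ \emph{null} if it tends to zero in $H^{\alpha+l}$. The odd and even parts of $L_{p_m}\varphi_m$ tend to zero separately, and the amplitudes in (\ref{lin}) tend to $1$. Thus $(i,1)$ and $(j,1)$ are null.

For $a=1,\dots,n$, let $X_a$ be the gradient on $S$ of the coordinate function $u_a$, regarded as a vector field. Then $\sum_aX_a^2=\Delta$ and $X_a\psi_0=v_a-u_a\psi_0$. It follows that $X_a\psi_m-(v_a-u_a\psi_m)\to0$ in $C^\infty$. By (\ref{kl}) and Lemma~\ref{bounded},
\begin{equation}\label{step}
\begin{split}
X_aE_l(\chi)&=E_{l-1}(v_a\chi)-(l-1)u_aE_l(\chi)+o(1)\\
&=E_{l-1}(v_a\chi)+o(1)
\end{split}
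\end{equation}
in $H^{\alpha+l-1}$. Applying this twice and using $\sum_av_a^2=1$, we get $\Delta E_l(\chi)=E_{l-2}(\chi)+o(1)$ in $H^{\alpha+l-2}$. Hence $(l,\chi)$ is null if and only if $(l-2,\chi)$ is null. As $i$ is odd and $j$ is even, $(l,1)$ is null for every $l$.

By (\ref{step}), if $(l,\chi)$ is null, so is $(l-1,v_a\chi)$. Therefore $(0,\chi)$ is null for every polynomial $\chi$. Since $\|E_0(\chi)\|_\alpha\le C|\chi|_0$, it is null for every smooth $\chi$.

Now let $\chi$ and $\chi_1$ be as in Lemma~\ref{polar}(iii), with $\chi_1=1$ near the support of $\chi$. By Lemma~\ref{bounded} and duality, the operators $T_0[\psi_m,1]^*:H^\alpha\to H^{2\alpha}$ are uniformly bounded. So $\chi_1T_0[\psi_m,1]^*E_0(\chi)\to0$ in $H^{2\alpha}$. Parts (i) and (iii) of Lemma~\ref{polar} allow us to replace $\psi_m$ by $\psi_0$ here, and we obtain
$$\chi_1R_0^2(\chi\varphi_m)\to0\quad\text{in }H^{2\alpha}.$$
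The function $R_0^2(\chi\varphi_m)$ is even, so the same holds with $\chi_1(-v)$ in place of $\chi_1(v)$. It also holds with $1-\chi_1(v)-\chi_1(-v)$, because the corresponding operator has a smooth kernel. Thus $R_0^2(\chi\varphi_m)\to0$ in $H^{2\alpha}$, and by (\ref{iso}) the even part of $\chi\varphi_m$ tends to zero in $L^2$. The support of $\chi$ is disjoint from its reflection in $o$, so $\chi\varphi_m\to0$ in $L^2$. Summing over a partition of unity contradicts $\|\varphi_m\|_0=1$.
\end{proof}

\begin{lem}\label{inverse}
For $p$ near $p_0$, the operator $L_p$ is a bijection of $C^\infty(S)$, and $(p,f)\mapsto L_p^{-1}f$ is tame.
\end{lem}

\begin{proof}
With $\psi=\psi_{\rho,t}$, define
$$(B_pg)(v)=\int_S\delta(\psi(v,u))\Bigl(\Lambda^\alpha g(u)+\ip{\nabla\Lambda^{\alpha-1}g(u)}{v}\Bigr)\,du,$$
and let $Q_p=L_pB_p$. The map $(p,g)\mapsto B_pg$ is tame by Lemma~\ref{tame}. We have $B_{p_0}=R_0\Lambda^\alpha-R_{-1}\Lambda^{\alpha-1}$, so $Q_{p_0}$ is invertible on $L^2$ by (\ref{iso}).

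Observe that
$$B_p=T_0[\psi,1]^*\Lambda^\alpha+\sum_\Omega T_0[\psi,\Omega\psi_0]^*\,\Omega\Lambda^{\alpha-1},$$
where $\Omega$ acts on $\psi_0$ in the variable $u$. By Lemma~\ref{polar}(ii), and (\ref{down}) if $i=-1$, the operator $Q_p$ is a finite sum of operators $D_1G_l[c_p]D_2$ with $l\ge0$. Here $c_p$ is a smooth tame function of $p$, and $D_1$ and $D_2$ have orders at most $\alpha+l$ and $\alpha$, respectively. Each of them is a fixed power of $\Lambda$, possibly multiplied by one of the fields $\Omega$. By Lemma~\ref{polar}(i), $Q_p$ depends continuously on $p$ in the operator norm on $L^2$. So $Q_p^{-1}$ exists and is uniformly bounded on $L^2$ for $p$ near $p_0$.

Conjugation by a rotation fixes $\Lambda$, acts linearly on the fields $\Omega$, and rotates $c_p$. Therefore the conjugate of $Q_p$ is a smooth function of the rotation, in operator norm. Moreover, for $p$ near $p_0$, each $m$-fold commutator of $Q_p$ with the fields $\Omega$ has norm at most $C_m\mu_m$, where $\mu_m=1+|p|_{m+N}$ and $N$ does not depend on $m$. We may assume that $\mu_0$ is bounded.

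Let $f$ be smooth and $g=Q_p^{-1}f$. By the previous paragraph, the rotated copies of $g$ depend smoothly, in $L^2$, on the rotation. Hence $g\in C^\infty(S)$. Applying up to $m$ of the fields $\Omega$ to the equation $Q_pg=f$, we find that
$$\|g\|_m\le C_m\Bigl(\|f\|_m+\sum_{\nu=1}^m\mu_\nu\|g\|_{m-\nu}\Bigr).$$
The standard interpolation inequalities give $\mu_\nu\mu_{m-\nu}\le C_m\mu_m$ and $\mu_\nu\|f\|_{m-\nu}\le C_m(\|f\|_m+\mu_m\|f\|_0)$. By induction,
\begin{equation}\label{est}
\|g\|_m\le C_m\bigl(\|f\|_m+\mu_m\|f\|_0\bigr)
\end{equation}
for all $m$. The map $(p,f)\mapsto g$ is continuous into $L^2$, and hence into $C^\infty(S)$, by (\ref{est}) and interpolation. By (\ref{est}) and the Sobolev embedding theorem, it is tame. Thus $B_pQ_p^{-1}$ is a tame right inverse of $L_p$. It is the inverse, because $L_p$ is injective by Lemma~\ref{lower}.
\end{proof}

The last lemma compares a smooth body with an arbitrary convex body.

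\begin{lem}\label{unique}
There are a neighborhood $U$ of $p_0$ and an $\eta_0>0$ with the following property. Let $(\rho,t)\in U$, and let $K$ be a convex body containing $o$ in its interior such that $|\log(\rho_K/\rho)|\le\eta_0$ on $S$. If $F_l(K,t)=F_l(\rho,t)$ for $l=1,2$, then $\rho_K=\rho$.
\end{lem}

\begin{proof}
Let $\varphi=\log(\rho_K/\rho)$, and suppose that $\eta=|\varphi|_0>0$. Put $f=1/\rho_K-1/\rho$, so that $|f|\le C\eta$. Along any great circle, the convexity of $K$ gives $(1/\rho_K)''+1/\rho_K\ge0$ in the sense of distributions. Hence $f''\ge-C$, and
$$f(\theta+s)\ge f(\theta)+sf'(\theta)-Cs^2$$
wherever $f'(\theta)$ exists. Taking $s=\pm\sqrt\eta$ shows that $|f'|\le C\sqrt\eta$. Since $\varphi=-\log(1+\rho f)$, we conclude that $\varphi$ is Lipschitz, with
\begin{equation}\label{lip}
|\nabla\varphi|\le C\sqrt\eta.
\end{equation}
In particular, $|\varphi|\ge\eta/2$ on a cap of radius $\eta/C$, and so
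\begin{equation}\label{l2}
\|\varphi\|_0\ge\eta^{(n+1)/2}/C.
\end{equation}

Let $l\in\{1,2\}$. For $|\sigma|\le\eta$, put $W_\sigma=T_l[\psi_{e^\sigma\rho,t},(e^\sigma\rho)^{n+l-1}]$. For smooth $g$, the function $(W_\sigma^*g)(v)$ is smooth in $(\sigma,v)$, and polar coordinates give
$$0=\int_S\bigl(F_l(K,t)-F_l(\rho,t)\bigr)g\,du=\int_S\int_0^{\varphi(v)}(W_\sigma^*g)(v)\,d\sigma\,dv.$$
Integrating by parts in $\sigma$, we obtain
\begin{equation}\label{taylor}
W_0\varphi=-\int_{-\eta}^{\eta}\frac{dW_\sigma}{d\sigma}\,\varphi_\sigma\,d\sigma,
\end{equation}
where $\varphi_\sigma=(\varphi-\sigma)_+$ for $\sigma>0$ and $\varphi_\sigma=(\sigma-\varphi)_+$ for $\sigma<0$.

The operator $dW_\sigma/d\sigma$ is the sum of an operator of type $T_{l-1}$ and one of type $T_l$. By Lemma~\ref{bounded}, it is uniformly bounded from $H^1$ to $H^{\alpha+l}$, provided that $U$ and $\eta_0$ are small. The function $\varphi_\sigma$ vanishes where $|\varphi|\le|\sigma|$, so (\ref{lip}) and Chebyshev's inequality give
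$$\|\varphi_\sigma\|_1\le C\sqrt\eta\,\min\{1,\|\varphi\|_0/|\sigma|\}.$$
Also, $W_0\varphi=D_\rho F_l(\rho,t)(\rho\varphi)$. We now use Lemma~\ref{lower} with $(i,j)=(1,2)$, followed by (\ref{taylor}) and (\ref{l2}), to get
$$\|\varphi\|_0\le C\sqrt\eta\int_0^\eta\min\{1,\|\varphi\|_0/\sigma\}\,d\sigma\le C\sqrt\eta\,\log(1/\eta)\,\|\varphi\|_0.$$
This is impossible if $\eta_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By Lemma~\ref{tame}, $\Phi$ is smooth tame near $p_0$. Its derivative is triangular, with diagonal entries $D_\rho(F_i+F_j)$ and the identity. The first entry is $L_p$ followed by a fixed tame isomorphism, namely $\Lambda^{-\alpha-i}$ on odd functions and $\Lambda^{-\alpha-j}$ on even functions. By Lemma~\ref{inverse}, $D\Phi(p)$ has a tame inverse for $p$ near $p_0$, and the Nash--Moser theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
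Take $(i,j)=(1,2)$, and let $c_0$ be the constant value of $F_2(B^n,0)$. For small $|\ee|$, Theorem~\ref{local} provides $\rho_\ee\in C^\infty(S)$, depending smoothly on $\ee$, with $\rho_0=1$ and $F_1(\rho_\ee,\ee t)+F_2(\rho_\ee,\ee t)=c_0$. Separating odd and even parts, we obtain
\begin{equation}\label{sol}
F_1(\rho_\ee,\ee t)=0,\qquad F_2(\rho_\ee,\ee t)=c_0.
\end{equation}
Since $\rho_\ee\to1$ in $C^2$, the body $K_\ee$ with radial function $\rho_\ee$ is convex with positive curvature for small $\ee$. By Lemma~\ref{float}, for $\ee>0$ the body $\ee^{-1}K_\ee$ floats in every position and has the water planes prescribed by $t$. Its volume is $\ee^{-n}V(K_\ee)$. On some interval $(0,\ee_0)$ this has negative derivative, and it tends to infinity as $\ee\to0$. So each large volume is attained for exactly one $\ee\in(0,\ee_0)$.

To prove uniqueness, let $J_m$ be convex bodies that float in every position, with $t_{J_m}=t$ and $V(J_m)\to\infty$. It suffices to show that for large $m$, $J_m$ is one of the bodies just constructed. Choose $\lambda_m\to0$ so that $J_m'=\lambda_mJ_m$ has the volume of $B^n$.

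We claim that $J_m'\to B^n$. If a convex body $J$ has width $w$ in the direction $u$, then $A_{J,u}\le nV(J)/w$, as one sees by inscribing two cones with a common base. So at least half the volume of $J$ lies at distance at least $w/(4n)$ from the water plane, and
$$\frac{w\,V(J)}{8n}\le2F_2(J,t_J)(u)\le w\,V(J).$$
By Lemma~\ref{float}, any two widths of $J_m'$ therefore have ratio at most $8n$. The volume is fixed, so the diameters are bounded. Each $J_m'$ meets all of its water planes, whose distances from $o$ tend uniformly to zero. Hence the $J_m'$ lie in a fixed ball.

Let $J$ be the limit of a subsequence. Then $V(J)=V(B^n)$, $F_1(J,0)=0$, and $F_2(J,0)$ is constant. Every hyperplane through $o$ bisects $J$, so $o$ is an interior point. In polar coordinates the two conditions say that $R_1(\rho_J^n)=0$ and that $R_2(\rho_J^{n+1})$ is constant. By (\ref{iso}), the first makes $\rho_J$ even, and then the second makes it constant. Thus $J=B^n$, and the claim follows from Blaschke's selection theorem.

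By the claim, the constants $F_2(J_m',\lambda_mt)$ tend to $c_0$. We can therefore choose $\ee_m$, with $\ee_m/\lambda_m\to1$, so that $F_2(\ee_mJ_m,\ee_mt)=c_0$. We also have $F_1(\ee_mJ_m,\ee_mt)=0$ and $\ee_mJ_m\to B^n$. For large $m$, (\ref{sol}) and Lemma~\ref{unique} give $\ee_mJ_m=K_{\ee_m}$, as required.

Finally, a symmetry of $K$ permutes its water planes. Conversely, if an isometry permutes them, then the image of $K$ floats in every position and has the same volume and water planes as $K$. By uniqueness, it equals $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
If $K=-K$ floats in every position, then $t_K=0$, and $K$ is a ball by the argument used for $J$ above. Its symmetry group is then infinite.

Suppose that $-I\notin\Gamma$. The $2|\Gamma|$ maps $\pm\gamma$, $\gamma\in\Gamma$, are distinct. So there is a small open cap $D$ whose images under these maps are at mutual distances greater than the diameter of $D$ and cover less than half of $S$. Choose a basis $w_1,\dots,w_n$ of $\R^n$ in $D$. Let $\beta\ge0$ be smooth and supported in $D$, with positive local maxima only at $w_1,\dots,w_n$, and with $\beta(w_\nu)=\nu$. Put
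$$t(u)=\sum_{\gamma\in\Gamma}\bigl(\beta(\gamma u)-\beta(-\gamma u)\bigr),$$
and let $K$ be given by Theorem~\ref{mainthm}. Then $K$ is invariant under $\Gamma$.

If $x\mapsto Qx+x_0$ is a symmetry of $K$, then $t(u)=t(Q^{-1}u)+\ip{x_0}u$. The functions $t$ and $t\circ Q^{-1}$ vanish on a common open set, so $x_0=o$. Looking at the local maxima of $t$, we see that $Q$ preserves each orbit $\Gamma w_\nu$. After composing with an element of $\Gamma$, we may assume that $Qw_1=w_1$. Then $Qw_\nu$ is a point of $\Gamma w_\nu$ whose distance from $w_1$ is at most the diameter of $D$. So $Qw_\nu=w_\nu$ for all $\nu$, and $Q=I$.
\end{proof}

\section{Concluding remarks}\label{conclude}

If $\rho_K$ is close to $1$ in $C^\infty(S)$, then $t_K$ is close to $0$, by the ordinary implicit function theorem. Theorem~\ref{local} therefore shows that, up to dilatation, the smooth bodies near $B^n$ that float in every position are parametrized by a neighborhood of $0$ in $C_o^\infty(S)$. Differentiating (\ref{sol}) at $\ee=0$ shows that the initial velocity $\dot\rho$ of $\rho_\ee$ is the odd solution of $R_1\dot\rho=V(B^{n-1})\,t$. Hence every smooth odd function is the initial velocity of a deformation of the ball through bodies that float in every position. This is the analogue of Guillemin's theorem \cite{Gu} on Zoll surfaces.

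By (\ref{iso}), the equations (\ref{sol}) have only one formal power series solution starting at $\rho_0=1$. Up to the normalization of size, Wegner's expansion with prescribed water planes is therefore the Taylor series of the family $\rho_\ee$. We have not proved that this series converges when $t$ is real analytic. Nor does the method apply to densities other than $1/2$, since Lemma~\ref{polar}(ii) requires $t$ to be odd.

Two other cases of Theorem~\ref{local} have a geometric meaning. For $(i,j)=(1,0)$, we obtain convex bodies whose volume-bisecting hyperplane sections all have the same area, with any sufficiently small smooth odd function as $t_K$. This concerns one of the variants of Ulam's problem raised in \cite[Problem~A6]{CFG}; see \cite{ARSY1} for work on these questions for bodies of revolution.

For $(i,j)=(-1,0)$, Brunn's theorem shows that the equation $F_{-1}=0$ places the maximal sections in the hyperplanes $u^\perp+t(u)u$. So near the ball, the inner section function and the positions of the maximal sections can be prescribed independently. Taking $t=0$ gives the origin-symmetric body of \cite{GRYZ}. Taking the inner section function to be constant, and $t$ a small multiple of the function in the proof of Corollary~\ref{groups} with $\Gamma=\{I\}$, gives convex bodies with constant inner section function and no symmetry at all. The examples in \cite{NRZ} are bodies of revolution.

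\begin{thebibliography}{99}

\bibitem{ARSY1} M.~A.~Alfonseca, D.~Ryabogin, A.~Stancu, and V.~Yaskin, \emph{On Croft, Falconer and Guy questions of uniqueness for bodies of revolution}, Pure Appl. Funct. Anal. \textbf{10} (2025), 1133--1159.

\bibitem{ARSY2} M.~A.~Alfonseca, D.~Ryabogin, A.~Stancu, and V.~Yaskin, \emph{On flotation, stability and related questions: a survey}, in: New Probes into Discrete and Convex Geometry (J.~Pach and G.~T\'oth, eds.), Springer, to appear.

\bibitem{AMN} L.~Ambrozio, F.~C.~Marques, and A.~Neves, \emph{Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}, arXiv:2112.01448.

\bibitem{Au} H.~Auerbach, \emph{Sur un probl\`eme de M.~Ulam concernant l'\'equilibre des corps flottants}, Studia Math. \textbf{7} (1938), 121--142.

\bibitem{CFG} H.~T.~Croft, K.~J.~Falconer, and R.~K.~Guy, \emph{Unsolved Problems in Geometry}, Springer, New York, 1991.

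\bibitem{Fa} K.~J.~Falconer, \emph{Applications of a result on spherical integration to the theory of convex sets}, Amer. Math. Monthly \textbf{90} (1983), 690--693.

\bibitem{FSWZ} D.~I.~Florentin, C.~Sch\"utt, E.~M.~Werner, and N.~Zhang, \emph{Convex floating bodies of equilibrium}, Proc. Amer. Math. Soc. \textbf{150} (2022), 3037--3048.

\bibitem{GRYZ} R.~J.~Gardner, D.~Ryabogin, V.~Yaskin, and A.~Zvavitch, \emph{A problem of Klee on inner section functions of convex bodies}, J. Differential Geom. \textbf{91} (2012), 261--279.

\bibitem{Gr} H.~Groemer, \emph{Geometric Applications of Fourier Series and Spherical Harmonics}, Cambridge University Press, Cambridge, 1996.

\bibitem{Gu} V.~Guillemin, \emph{The Radon transform on Zoll surfaces}, Adv. Math. \textbf{22} (1976), 85--119.

\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{Geometric Asymptotics}, Amer. Math. Soc., Providence, RI, 1977.

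\bibitem{Ha} R.~S.~Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. (N.S.) \textbf{7} (1982), 65--222.

\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, Berlin, 1985.

\bibitem{NRZ} F.~Nazarov, D.~Ryabogin, and A.~Zvavitch, \emph{An asymmetric convex body with maximal sections of constant volume}, J. Amer. Math. Soc. \textbf{27} (2014), 43--68.

\bibitem{Ry} D.~Ryabogin, \emph{A negative answer to Ulam's Problem 19 from the Scottish Book}, Ann. of Math. (2) \textbf{195} (2022), 1111--1150.

\bibitem{Sc} R.~Schneider, \emph{Functional equations connected with rotations and their geometric applications}, Enseign. Math. (2) \textbf{16} (1970), 297--305.

\bibitem{Va} P.~L.~V\'arkonyi, \emph{Neutrally floating objects of density $1/2$ in three dimensions}, Stud. Appl. Math. \textbf{130} (2013), 295--315.

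\bibitem{We1} F.~Wegner, \emph{Floating bodies of equilibrium}, Stud. Appl. Math. \textbf{111} (2003), 167--183.

\bibitem{We2} F.~Wegner, \emph{Floating bodies of equilibrium at density $1/2$ in arbitrary dimensions}, arXiv:0902.3538.

\end{thebibliography}

\end{document}
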